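# Full Splitting of Smooth Convex Functions and Monotone Operators into Convex Blocks of Four Variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Proximal splitting methods apply to problems that are presented as assemblies of simple convex pieces. We prove that every sufficiently smooth strongly convex function has such a presentation. On a compact convex subset of $\mathbb R^n$, it is exactly the marginal of a finite sum of real-valued convex functions of four variables composed with linear operators. The block size does not depend on $n$, and no algebraic structure is assumed. Likewise, every sufficiently smooth strongly monotone operator is assembled from one skew linear operator and finitely many four-dimensional subdifferentials. If either smoothness or strong convexity is dropped, no block size independent of $n$ suffices. The proof rests on a superposition theorem of Kolmogorov type in which the outer function is smooth and is stationary with respect to the inner variables.

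**MSC2020 subject classification:** 26B25, 26B40, 47H05, 49M27, 90C25.

## 1. Introduction

The subject of this paper is the scope of splitting methods. These methods reduce a convex problem to linear operations and to the proximity operators of its components. Briceño-Arias and Combettes [6] showed that the reduction remains possible when the components enter through nonlinear compositions. Their framework starts from a decomposition supplied by the user. We ask which functions possess a decomposition at all, and we measure the simplicity of a component by its number of variables.

**Problem 1.1.** Let $X\subset\mathbb R^n$ be a compact convex set with nonempty interior, let $f\colon X\to\mathbb R$, and let $d\geq1$. Find a Euclidean space $U$, finitely many convex functions $g_i\colon\mathbb R^d\to\mathbb R$, and linear operators $L_i\colon\mathbb R^n\times U\to\mathbb R^d$ such that
$$
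(\forall x\in X)\qquad f(x)=\min_{u\in U}\ \sum_i g_i\big(L_i(x,u)\big).\tag{1.1}
$$
When this is possible, $f$ is called *$d$-splittable* on $X$.

The functions $g_i$ are real-valued, so the sum in (1.1) can be subdifferentiated term by term without qualification conditions.

**Example 1.2.** Auxiliary variables can remove a coupling between all the coordinates. Thus $\ln\sum_je^{x_j}=\min_{u\in\mathbb R}\big(u-1+\sum_je^{x_j-u}\big)$ is $1$-splittable.

**Example 1.3.** If $\phi$ is convex and increasing, (1.1) gives $\phi(f(x))=\min_u\phi\big(\sum_ig_i(L_i(x,u))\big)$. The inner function is now block separable. The algorithms of [6] can then replace the proximity operator of $f$ by proximity operators in dimension $d$.

The algorithmic literature, including recent work on nonlinear compositions [2, 6], takes the decomposition as given. Its existence has been studied in the language of conic lifts [11, 21]. Fawzi [9], Averkov [3], and Saunderson [18] proved that the positive semidefinite cones require blocks whose size grows with the dimension. In the positive direction, there is a calculus for functions given by explicit formulas [4]. There are also theorems on smooth, positively curved *semialgebraic* bodies: Helton and Nie [12] obtained semidefinite lifts, and Scheiderer [19] obtained lifts with $2\times2$ blocks. Such blocks produce only semialgebraic sets.

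For general functions, Problem 1.1 is a convex counterpart of Hilbert's thirteenth problem. The superposition theorems of Kolmogorov and Arnold [1, 13, 14] do not solve it, as they use nonconvex components and compositions that destroy convexity. Convex network architectures inspired by those theorems [8] provide approximations. To our knowledge, no bound on $d$ independent of $n$ was available even for real-analytic strongly convex functions.

We prove that $d=4$ suffices whenever $f$ has a positive definite Hessian and is of class $C^r$, where
$$
r=4(n+2)^3.\tag{1.2}
$$
The main step is to write an arbitrary $C^r$ function $h$ as
$$
h(x)=F(x,t(x)),\qquad \nabla F(x,t(x))=(\nabla h(x),0).\tag{1.3}
$$
Here $t$ is a superposition of Lipschitzian functions of three variables, and $F$ is a superposition of $C^2$ functions of three variables. Since $F$ is stationary in its second argument, the roughness of $t$ contributes only second-order terms. A quadratic absorbs these terms, and each function of three variables then yields one convex block, whose variables are its three inputs and its output.

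The same construction answers the corresponding question for the monotone+skew model of [5].

**Problem 1.4.** Let $X$ be as in Problem 1.1 and let $A\colon X\to\mathbb R^n$. Find $U$, $g_i$, and $L_i$ as in Problem 1.1, together with a skew linear operator $S$ on $\mathbb R^n\times U$, such that, for every $x\in\operatorname{int}X$ and every $x^*\in\mathbb R^n$,
$$
x^*=Ax\quad\Longleftrightarrow\quad(\exists u\in U)\ \ (x^*,0)\in S(x,u)+\sum_iL_i^*\,\partial g_i\big(L_i(x,u)\big).\tag{1.4}
$$

Section 2 introduces the kernels that serve as certificates of splittability. Section 3 establishes (1.3). Section 4 contains the main result, Theorem 4.2, and shows that neither of its two hypotheses can be removed. Problem 1.4 is treated in Section 5, and Section 6 gives applications.

## 2. Notation and preliminary results

Throughout, $X$ is as in Problem 1.1, $r$ is given by (1.2), $\Omega=[0,1]^n$, and $\|h\|_s=\max_{|\beta|\leq s}\sup_\Omega|\partial^\beta h|$. Euclidean norms are written $|\cdot|$. A *split function* is a finite sum $\sum_ig_i\circ L_i$ in which each $g_i\colon\mathbb R^4\to\mathbb R$ is convex and each $L_i$ is linear. Split functions form a convex cone that contains the affine functions.

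A *kernel* is a real function of $(x,y)\in X\times X$. For a map $w$ we write $\Delta w=w(x)-w(y)$; in particular, $\Delta x=x-y$. The Bregman kernel of a differentiable function $f$ is
$$
D_f=\Delta f-\langle\nabla f(y),\Delta x\rangle .
$$
The *$\varepsilon$-entropy* of a class of functions is the logarithm of the least number of uniform balls of radius $\varepsilon$ that cover it.

**Lemma 2.1.** *The following hold.*

1. *[16] A real Lipschitzian function on a subset of $\mathbb R^m$ has a Lipschitzian extension to $\mathbb R^m$.*
2. *[7] A uniformly bounded, uniformly Lipschitzian class of convex functions on a cube in $\mathbb R^d$ has $\varepsilon$-entropy $O(\varepsilon^{-d/2})$.*
3. *[15] For $s\geq 1$, a ball of $C^s$ functions on a cube in $\mathbb R^n$ has $\varepsilon$-entropy at least $c\,\varepsilon^{-n/s}$ for some $c>0$ and all small $\varepsilon$.*
4. *[18, Example 1.3 and Theorem 1.4] The cone of positive semidefinite matrices of order $m+1$ is not a linear image of a linear section of a finite product of closed convex cones of dimension at most $m$.*

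The next definition and lemma adapt the factorization principle of [11, 21].

**Definition 2.2.** A kernel is *elementary* if it is nonnegative and has the form
$$
\Delta q-\langle s(y),\Delta w\rangle,
$$
where $q\colon X\to\mathbb R$, $w\colon X\to\mathbb R^4$, and $s\colon X\to\mathbb R^4$, with $s$ bounded. The convex cone of finite sums of elementary kernels is denoted by $\mathscr C$.

For instance, $(\Delta w)^2$ is elementary for every bounded real function $w$: take $q=w^2$ and $s=2w$.

**Lemma 2.3.** *Let $N\in\mathscr C$. Then there exist a Euclidean space $U$, a split function $\Phi$ on $\mathbb R^n\times U$, and points $p(x)=(x,u(x))$ and $p^*(x)\in\partial\Phi(p(x))$, for $x\in X$, such that $p(X)$ affinely spans $\mathbb R^n\times U$ and*
$$
N(x,y)=\Phi(p(x))-\Phi(p(y))-\langle p^*(y),\Delta p\rangle.\tag{2.1}
$$

*Proof.* Let $(q_i,w_i,s_i)$ be the data of the elementary summands of $N$, and set
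$$
g_i(\omega)=\sup_{y\in X}\big(q_i(y)+\langle s_i(y),\omega-w_i(y)\rangle\big).
$$
Nonnegativity of the summands gives $g_i(w_i(x))=q_i(x)$, and hence $s_i(x)\in\partial g_i(w_i(x))$. As $s_i$ is bounded, the convex function $g_i$ is finite on $\mathbb R^4$.

The affine hull of the points $(x,(w_i(x))_i)$ projects onto $\mathbb R^n$. It therefore has a bijective affine parametrization of the form $(x,u)\mapsto(x,(L_i(x,u)+c_i)_i)$. Let $p(x)$ be the parameter of $(x,(w_i(x))_i)$, and take $\Phi=\sum_ig_i(L_i\cdot+c_i)$ and $p^*=\sum_iL_i^*s_i$. ∎

Polynomial kernels are handled by an elementary form of an argument of Scheiderer [19].

**Lemma 2.4.** *Let $H(x,y)$ be a symmetric matrix with polynomial entries which is positive definite on $X\times X$. Then $\langle\Delta x,H(x,y)\Delta x\rangle\in\mathscr C$.*

*Proof.* We use twice the fact that a compact subset of an open convex set lies in a polytope contained in that set.

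Write $H(x,y)=\widehat H(m(x),y)$, where $m(x)$ is a vector of monomials and $\widehat H$ is linear in its first argument. The set of those $a$ for which $\widehat H(a,y)$ is positive definite for all $y\in X$ is open and convex, and it contains $m(X)$. Hence every $m(x)$ is a convex combination of finitely many fixed points $a_j$ of this set. In turn, the matrices $\widehat H(a_j,y)$ are convex combinations of finitely many fixed positive definite matrices.

Decomposing the latter into rank-one matrices, we express the kernel as a finite sum of terms $\alpha(x)\beta(y)(\Delta\ell)^2$, where $\ell$ is a linear form and $\alpha,\beta$ take values in $[0,1]$. Such a term is elementary, with $q=0$, $w=\alpha\cdot(1,\ell,\ell^2,0)$, and $s=-\beta\cdot(\ell^2,-2\ell,1,0)$. ∎

## 3. Stationary superpositions

**Definition 3.1.** A *circuit* is a finite list of real functions $z_\nu$ on a Euclidean space. It begins with the coordinate functions. Every other entry has the form $z_\nu=\psi_\nu(u_\nu)$, where $u_\nu$ is a triple of earlier entries and $\psi_\nu\colon\mathbb R^3\to\mathbb R$ is called a *gate*. The circuit *computes* its entries. It is *Lipschitzian* if its gates are Lipschitzian, and *smooth* if they are of class $C^2$.

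To obtain (1.3), we first expand $h$ into products of univariate splines supported on cells of rapidly decreasing sizes. We then encode the cells that contain $x$ by a point $t(x)$ of the plane, so that one gate can evaluate the factors in one variable for infinitely many cells at once. Finally, we multiply these sums and cancel all cross terms exactly. The use of tree-like inner maps goes back to Kolmogorov [13], and the use of thin gaps to keep inner maps Lipschitzian goes back to Fridman [10].

**Notation 3.2.** Set
$$
b_j=j(n+1)+3,\qquad \sigma=b_{n+1}+1,\qquad \gamma_j=j(2\sigma+3)-2 .
$$
Then $\gamma_n=2n^3+4n^2+13n-2\leq r/2-1$. Set $\theta=3r+10$ and fix an integer $J$ with $2^J\geq n(\sigma\theta+1)$.

A *level* is an integer $k\geq k_0$, where $k_0=k_0(n)$ is large enough for the numerical inequalities below. For each level, set
$$
\rho_k=2^{-2^k},\qquad\eta_k=2^{-k}\rho_k,\qquad G_k=(\mathbb Z+\tfrac12)\rho_k .
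$$
Thus $\rho_{k+1}=\rho_k^2$. Moreover, $\eta_k$ and $\rho_k/2$ are integer multiples of $\rho_{k+1}$, and $\eta_k>5\rho_{k+1}$.

In this section, $C$ and the constants implied by $O(\cdot)$ depend only on $n$. A smooth circuit is called *bounded* if its length is $O(1)$ and the $C^2$ norms of its gates on each ball are bounded in terms of $n$ and the ball only.

### 3.1. Cells

Define
$$
Z_k=\big\{\xi\in\mathbb R\mid \operatorname{dist}(\xi,G_k)\leq\eta_k\ \text{ and }\ (\forall m>k)\ \operatorname{dist}(\xi,G_m)\geq2\eta_m\big\}.
$$
This closed set is $\rho_k$-periodic. Let $\mu_k$ be the measure of $Z_k\cap[0,\rho_k]$.

**Lemma 3.3.** *The following hold.*

1. *$G_k\subset Z_k$ and $\mu_k\geq\eta_k$.*
2. *An interval of length $5\rho_k$ meets at most one of the sets $Z_l$ with $l<k$.*
3. *If $l<k$, those sets $Z_l\cap[i\rho_k,(i+1)\rho_k]$, $i\in\mathbb Z$, that have positive measure all have the same measure.*

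*Proof.* 1: For $m>k$ we have $G_k\subset\rho_m\mathbb Z$, and $\rho_m\mathbb Z$ lies at distance $\rho_m/2\geq2\eta_m$ from $G_m$. The condition indexed by $m$ removes the fraction $2^{2-m}$ of each interval $[c-\eta_k,c+\eta_k]$, $c\in G_k$. These fractions add up to at most $1/2$.

2: If $l<m<k$, then $\operatorname{dist}(Z_l,Z_m)\geq\eta_m>5\rho_k$.

3: In the definition of $Z_l$, each condition of index less than $k$ holds either everywhere or nowhere on $\left]i\rho_k,(i+1)\rho_k\right[$. The other conditions are $\rho_k$-periodic. ∎

An *interval of level $k$* is a set $I=[c-\frac52\rho_k,c+\frac52\rho_k]$ with $c\in G_k\cap[-\rho_k,1+\rho_k]$. There are at most $2/\rho_k$ of them. We attach two functions to $I$.

The first is a spline. Let $\omega$ vanish outside $[-1,1]$ and be given on $[-1,1]$ by
$$
\omega(\xi)=\int_{|\xi|}^1s^r(1-s)^r\,ds\Big/\int_0^1s^r(1-s)^r\,ds,
$$
and set $\varphi_I(\xi)=\omega((\xi-c)/\rho_k)$. This is a $C^r$ piecewise polynomial of degree $2r+1$ with knots in $G_k$. The functions $\varphi_I$ of level $k$ sum to $1$ on $[0,1]$.

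The second is a cutoff that varies only on $Z_k$. With $I^-=[c-\frac52\rho_k,c-\frac32\rho_k]$ and $I^+=[c+\frac32\rho_k,c+\frac52\rho_k]$, set
$$
\chi_I(\xi)=\frac1{\mu_k}\int_{-\infty}^{\xi}\big(1_{Z_k\cap I^-}-1_{Z_k\cap I^+}\big).
$$
It takes values in $[0,1]$, equals $1$ on $\operatorname{supp}\varphi_I$, vanishes outside $\operatorname{int}I$, and is $\rho_k^{-2}$-Lipschitzian.

We color the intervals greedily, in order of increasing level. An interval $I$ of level $k$ must avoid the colors of the other intervals of level $k$ that it meets. If $I$ meets some $Z_l$ with $l<k$, it must also avoid the colors of the intervals of level $l$ that it meets. There are at most $10$ intervals of the first kind and, by Lemma 3.3(2), at most $6$ of the second. Hence $17$ colors suffice.

A *cell of level $k$* in $\mathbb R^j$ is a product $Q=I_1\times\dots\times I_j$ of intervals of level $k$. We denote its center by $c_Q$ and set
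$$
\rho_Q=\rho_k,\qquad \varphi_Q(x)=\prod_{i\leq j}\varphi_{I_i}(x_i),\qquad\chi_Q(x)=\min_{i\leq j}\chi_{I_i}(x_i).
$$
A *type* consists of $n$ colors and a residue class modulo $J$. Given a type and $j\leq n$, let $\mathscr Q_j$ be the set of cells in $\mathbb R^j$ whose level lies in that class and whose $i$th side has the $i$th color for every $i\leq j$. Each cell in $\mathbb R^n$ has exactly one of the $17^nJ$ types.

**Lemma 3.4.** *Fix a type and $j\leq n$. Then the cells in $\mathscr Q_j$ have the following properties.*

1. *Distinct cells of the same level are disjoint.*
2. *If $P$ has lower level than $Q$, then $\chi_P$ is constant on $Q$. In addition, for each side $I$ of $P$, $\varphi_I$ is a polynomial on the corresponding side of $Q$.*
3. *Let $P$ have level $l<k$. Consider $0$ together with the values of $\chi_P$ on the cells with levels in $\left]l,k\right]$. Any two distinct numbers in this set differ by at least $\rho_k$.*

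*Proof.* 1: This follows from the coloring.

2: Let $I$, of level $l$, be a side of $P$, and let $I'$ be the corresponding side of $Q$. They have the same color, so $I'$ misses $I$ or misses $Z_l$. In the first case $\chi_I$ and $\varphi_I$ vanish on $I'$. In the second, $\chi_I$ is constant on $I'$, and $I'$ contains no knot of $\varphi_I$ because $G_l\subset Z_l$.

3: Let $M\leq1/\rho_k$ be the number of intervals $[i\rho_k,(i+1)\rho_k]\subset[0,\rho_l]$ in which $Z_l$ has positive measure. By Lemma 3.3(3), $\chi_P$ maps $\rho_k\mathbb Z^j$ into $M^{-1}\mathbb Z$. Each cell under consideration meets $\rho_k\mathbb Z^j$, and $\chi_P$ is constant on it. ∎

**Lemma 3.5.** *Let $h\in C^r(\Omega)$ with $\|h\|_r\leq1$. Then there are coefficients $w_{Q,\alpha}=O(\rho_Q^{\gamma_n})$ such that*
$$
h(x)=\sum_Q\ \sum_{|\alpha|<r}w_{Q,\alpha}\,\varphi_Q(x)\Big(\frac{x-c_Q}{\rho_Q}\Big)^{\alpha}\tag{3.1}
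$$
*in $C^1(\Omega)$, where $Q$ runs over all cells in $\mathbb R^n$, level by level.*

*Proof.* Let $T_Q$ denote Taylor expansion of degree $r-1$ at a fixed point of $\Omega\cap\operatorname{supp}\varphi_Q$. Put $h_{k_0}=h$ and, summing over the cells of level $k$,
$$
h_{k+1}=h_k-\sum_Q\varphi_Q\,T_Qh_k=\sum_Q\varphi_Q\,(h_k-T_Qh_k)\quad\text{on }\Omega .
$$
The supports have bounded overlap, so the formulas of Taylor and Leibniz give
$$
\|h_{k+1}\|_s\leq C\rho_k^{\,r-s}\|h_k\|_r\qquad(0\leq s\leq r).
$$
Taking $s=r$ gives $\|h_k\|_r\leq C^k$. Taking $s=1$ then gives $h_k\to0$ in $C^1(\Omega)$.

For $k>k_0$, the coefficients of $T_Qh_k$ in the variable $(x-c_Q)/\rho_k$ are
$$
O\Big(\max_{s<r}\rho_k^s\|h_k\|_s\Big)=O(C^k\rho_{k-1}^{\,r})=O(C^k\rho_k^{\,r/2})=O(\rho_k^{\gamma_n}).
$$
For $k=k_0$ they are $O(1)$, which suffices because $k_0$ depends only on $n$. ∎

### 3.2. Planar addresses

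Fix a type. For each $j\leq n$, enumerate $\mathscr Q_j$ by increasing level and choose unit vectors $v_Q\in\mathbb R^2$ successively so that
$$
|\det(v_P,v_Q)|\geq\rho_P^{\,n+1}\quad\text{whenever $P$ precedes $Q$.}\tag{3.2}
$$
This is possible because $P$ forbids a fraction at most $\rho_P^{\,n+1}$ of the circle, and $\sum_k(2/\rho_k)^n\rho_k^{\,n+1}<1$. Define
$$
t_j\colon\mathbb R^j\to\mathbb R^2\colon x\mapsto\sum_{Q\in\mathscr Q_j}\rho_Q^{\,b_j}\chi_Q(x)\,v_Q .
$$

**Proposition 3.6.** *The following hold.*

1. *For every $j\leq n$ and all $x,y\in\mathbb R^j$, $\ \sum_{Q\in\mathscr Q_j}\rho_Q^{\,b_{j+1}}|\Delta\chi_Q|\leq3|\Delta t_j|$.*
2. *A Lipschitzian circuit computes both components of $t_n$.*

*Proof.* 1: Write $b=b_j\geq n+4$ and $a_Q=\rho_Q^{\,b}|\Delta\chi_Q|$. We may assume that some $a_Q$ is nonzero. Let $l$ be the lowest level at which this happens, and put $\epsilon=\rho_l^{\,n+1}$. We show that at most two terms matter.

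At each level at most two numbers $a_Q$ are nonzero. Hence those of level at least $k$ sum to at most $3\rho_k^{\,b}$. Suppose now that $P$ has level $m<k$ and that $a_P>0$. Suppose also that each of the points $x$ and $y$ is a zero of $\chi_P$ or lies in a cell with level in $\left]m,k\right]$. Then $a_P\geq\rho_m^{\,b}\rho_k$ by Lemma 3.4(3). Since $\rho_k\leq\rho_m^2$ and $m\geq l$, we obtain
$$
\sum_{\text{level}(Q)\geq k}a_Q\ \leq\ 3\rho_m^{\,b-2}a_P\ \leq\ \frac{\epsilon}{8}\,a_P.\tag{3.3}
$$

By Lemma 3.4(2), no cell of level greater than $l$ contains both $x$ and $y$. The cells with $a_Q>0$ therefore fall into three groups:

- the *$x$-list*, consisting of the cells with $\chi_Q(x)>0=\chi_Q(y)$, ordered by level;
- the *$y$-list*, defined symmetrically;
- at most one cell $P_0$, of level $l$, with $\chi_{P_0}$ positive at both points.

Each list has at most one cell per level. By (3.3), the terms after the first in each list sum to at most $\epsilon/8$ times the first.

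Suppose that $P_0$ exists and that both lists are nonempty. Then both lists start at levels greater than $l$. Apply (3.3) to $P_0$, with $k$ the larger of the two starting levels. It shows that a list starting at level $k$ has total at most $\epsilon a_{P_0}/8$.

In all cases, we can thus retain at most two cells, one of them of level $l$, so that the remaining terms sum to at most $\epsilon a/4$, where $a$ is the largest retained term. By (3.2), the contribution of the retained cells to $\Delta t_j$ has norm at least $\epsilon a$. Consequently
$$
|\Delta t_j|\geq\tfrac34\epsilon a\qquad\text{and}\qquad\sum_Q\rho_Q^{\,n+1}a_Q\leq\tfrac94\epsilon a,
$$
which proves the claim.

2: The map $t_1$ is Lipschitzian. A cell of $\mathscr Q_{j+1}$ has the form $Q\times I$ with $Q\in\mathscr Q_j$, and
$$
|\Delta\chi_{Q\times I}|\leq|\Delta\chi_Q|+\rho_Q^{-2}|\Delta x_{j+1}|.
$$
At most two cells per level contribute to $\Delta t_{j+1}$, so part 1 yields
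$$
|\Delta t_{j+1}|\leq6|\Delta t_j|+|\Delta x_{j+1}|.
$$
Hence each component of $t_{j+1}$ is a Lipschitzian function of $(t_j,x_{j+1})\in\mathbb R^3$. Lemma 2.1(1) extends it to a gate. ∎

From now on, $t=t_n$ and $\mathscr Q=\mathscr Q_n$. For $Q\in\mathscr Q$, put $\delta_Q=\rho_Q^{\,\sigma}$ and $S_Q=t(c_Q)+[-4\delta_Q,4\delta_Q]^2$.

**Lemma 3.7.** *Squares $S_Q$ of the same level are pairwise disjoint, and $t(x)\in S_Q$ implies $x\in\operatorname{int}Q$. Moreover, there are $C^2$ functions $\zeta_Q\colon\mathbb R^2\to[0,1]$, supported in $S_Q$, such that the following hold.*

1. *The derivatives of $\zeta_Q$ of order $s\leq2$ are $O(\delta_Q^{-s})$.*
2. *If $x\in\operatorname{supp}\varphi_Q$, then $\zeta_Q=1$ near $t(x)$.*
3. *If $P$ has lower level than $Q$, then $\zeta_P$ coincides on $S_Q$ with a polynomial of degree at most $10$ whose coefficients are $O(\delta_P^{-10})$.*

*Proof.* If $x\notin\operatorname{int}Q$, then $\chi_Q(x)=0$, whereas $\chi_Q(c_Q)=1$. Proposition 3.6(1) gives
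$$
|t(x)-t(c_Q)|\geq\rho_Q^{\,\sigma-1}/3>12\delta_Q .
$$
This proves the first two assertions.

If $x\in\operatorname{supp}\varphi_Q$, then $\chi_P(x)=\chi_P(c_Q)$ for all $P$ of level at most that of $Q$. Therefore
$$
|t(x)-t(c_Q)|\leq3\rho_Q^{\,2b_n}<\delta_Q.\tag{3.4}
$$
Let $\vartheta\colon\mathbb R\to[0,1]$ be the even $C^2$ function that equals $1$ on $[0,1]$, is a quintic polynomial on $[1,2]$, and vanishes beyond $2$. Writing $t(c_Q)=(e_1,e_2)$, set
$$
\zeta_Q(\tau)=\prod_{i=1}^2\vartheta\Big(\frac{\tau_i-e_i}{\lambda_Q\delta_Q}\Big),\qquad\text{where }\lambda_Q\in[1,2].
$$
Property 1 is clear, and property 2 follows from (3.4).

The function $\zeta_P$ is piecewise polynomial, and its pieces are separated by eight lines. Let $l$ be the level of $P$. For a given $Q$, the values of $\lambda_P$ for which one of these lines meets $S_Q$ form a set of measure at most $64\delta_Q/\delta_P$. The sum of these bounds over all $Q$ of level greater than $l$ is at most
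$$
64\sum_{k>l}(2/\rho_k)^n\rho_k^{\,\sigma/2}<1 .
$$
We choose $\lambda_P$ outside all these sets, and property 3 follows. ∎

### 3.3. Exact cancellation of cross terms

Keep the type fixed, and fix a multi-index $\alpha$ with $|\alpha|<r$. For $Q=I_1\times\dots\times I_n\in\mathscr Q$, define functions on $\mathbb R^n\times\mathbb R^2$ by
$$
\pi_{Q,i}(x,\tau)=\varphi_{I_i}(x_i)\Big(\frac{x_i-c_{Q,i}}{\rho_Q}\Big)^{\alpha_i}\zeta_Q(\tau),\qquad\Pi_{Q,j}=\prod_{i\leq j}\pi_{Q,i}.
$$
For $C^1$ functions on this space, write $F\doteq F'$ if they have the same value and the same gradient at $(x,t(x))$ for every $x\in\Omega$. This relation is preserved by sums, products, and $C^1$ limits.

**Proposition 3.8.** *Let $1\leq j\leq n$ and let $w_Q=O(\rho_Q^{\gamma_j})$. Then a bounded smooth circuit computes a function $F$ such that $F\doteq\sum_{Q\in\mathscr Q}w_Q\Pi_{Q,j}$.*

*Proof.* The functions $\pi_{Q,i}$ and $\Pi_{Q,j}$ have $C^2$ norm $O(\rho_Q^{-2\sigma})$. Those attached to distinct cells of the same level have disjoint supports. Since $\gamma_1=2\sigma+1$, all series below converge in $C^2$ on bounded sets. In particular, for every $i$,
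$$
\text{if }w_Q=O(\rho_Q^{\gamma_1}),\text{ then }\sum_Qw_Q\pi_{Q,i}\text{ is a single gate in }(x_i,\tau_1,\tau_2),\text{ of $C^2$ norm }O(1).\tag{3.5}
$$
This settles the case $j=1$.

Assume the claim for some $j<n$, and let $w_Q=O(\rho_Q^{\gamma_{j+1}})$. As $\gamma_{j+1}=\gamma_j+\gamma_1+2$, we can write $w_Q=w_Q'w_Q''$ with $w_Q'=O(\rho_Q^{\gamma_j+1})$ and $w_Q''=\rho_Q^{\gamma_1+1}$. Set
$$
V=\sum_Qw_Q'\Pi_{Q,j},\qquad W=\sum_Qw_Q''\pi_{Q,j+1}.
$$
Let $V_{<Q}$ and $W_{<Q}$ be the partial sums over the cells of lower level than $Q$. Products of terms from distinct cells of the same level vanish. Hence
$$
\sum_Qw_Q\Pi_{Q,j+1}=VW-\sum_Qw_Q'\Pi_{Q,j}W_{<Q}-\sum_Qw_Q''\pi_{Q,j+1}V_{<Q}.\tag{3.6}
$$

By Lemmas 3.4(2) and 3.7(3), $V_{<Q}$ and $W_{<Q}$ coincide on $Q\times S_Q$ with polynomials
$$
\sum_\beta V_{Q,\beta}\,(x,\tau)^\beta\qquad\text{and}\qquad\sum_\beta W_{Q,\beta}\,(x,\tau)^\beta
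$$
of degree at most $n\theta$. Let $k$ be the level of $Q$. The cells in these partial sums have level at most $k-J$, so there are $O(\rho_{k-J}^{-n})$ of them. Each contributes coefficients that are $O(\rho_{k-J}^{-n\sigma\theta})$. By the choice of $J$,
$$
V_{Q,\beta}=O(\rho_Q^{-1})\qquad\text{and}\qquad W_{Q,\beta}=O(\rho_Q^{-1}).\tag{3.7}
$$

We may substitute these polynomials in (3.6) without changing values or gradients at the points $(x,t(x))$. Indeed, if $t(x)\in\operatorname{int}S_Q$, then $(x,t(x))$ is interior to $Q\times S_Q$ by Lemma 3.7. Otherwise $\zeta_Q$ and $\nabla\zeta_Q$ vanish at $t(x)$, so the terms indexed by $Q$ vanish with their gradients before and after the substitution. We obtain
$$
\sum_Qw_Q\Pi_{Q,j+1}\doteq VW-\sum_{|\beta|\leq n\theta}(x,\tau)^\beta\Big(\sum_Qw_Q'W_{Q,\beta}\,\Pi_{Q,j}+\sum_Qw_Q''V_{Q,\beta}\,\pi_{Q,j+1}\Big).
$$
In view of (3.7), the induction hypothesis applies to $V$ and to the first inner sum, while (3.5) applies to $W$ and to the second inner sum. What remains is $O(1)$ sums, differences, and products, and these are smooth gates. ∎

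**Theorem 3.9.** *There is a map $\boldsymbol t\colon\mathbb R^n\to\mathbb R^m$, depending only on $n$ and computed by a Lipschitzian circuit, with the following property. For every $h\in C^r(\Omega)$ with $\|h\|_r\leq1$, a bounded smooth circuit computes a function $F\colon\mathbb R^n\times\mathbb R^m\to\mathbb R$ such that*
$$
(\forall x\in\Omega)\qquad F(x,\boldsymbol t(x))=h(x)\quad\text{and}\quad\nabla F(x,\boldsymbol t(x))=(\nabla h(x),0).\tag{3.8}
$$

*Proof.* For each type and each $\alpha$, Lemma 3.7(2) gives
$$
\Pi_{Q,n}\doteq\varphi_Q(x)\Big(\frac{x-c_Q}{\rho_Q}\Big)^\alpha,
$$
and the right-hand side does not depend on $\tau$. Apply Proposition 3.8 with $j=n$ to the coefficients $w_{Q,\alpha}$ of Lemma 3.5. Let $\boldsymbol t$ collect the maps $t$ of all the types, and let $F$ be the sum of the resulting functions over all types and all $\alpha$. Then (3.8) follows from (3.1), and Proposition 3.6(2) provides the circuit for $\boldsymbol t$. ∎

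## 4. Splitting of convex functions

### 4.1. Four variables suffice

We first turn each gate into an elementary kernel.

**Proposition 4.1.** *There is a constant $\kappa=\kappa(n)\geq1$ such that, whenever $X\subset\Omega$ and $h\in C^r(\Omega)$ satisfies $\|h\|_r\leq1$, the following hold.*

1. *$\kappa|\Delta x|^2+D_h\in\mathscr C$.*
2. *$\kappa|\Delta x|^2-(\Delta h)^2\in\mathscr C$.*

*Proof.* Feed the circuit for $\boldsymbol t$ into the circuit for $F$ in Theorem 3.9. We obtain one circuit $z_\nu=\psi_\nu(u_\nu)$ with input $x$, and we may assume that its last entry equals $h$ on $\Omega$. Its length and its entries on $\Omega$ are bounded in terms of $n$. Thus $|\Delta z_\nu|\leq C|\Delta u_\nu|$, where $C$ depends only on $n$. For each gate of the smooth circuit, the remainder
$$
R_\nu=\Delta z_\nu-\langle\nabla\psi_\nu(u_\nu(y)),\Delta u_\nu\rangle
$$
satisfies $|R_\nu|\leq C|\Delta u_\nu|^2$.

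1: For an entry $z$ of the smooth circuit, regarded as a function of $(x,\tau)$, let $E_z$ be its Bregman kernel evaluated at the pair $(x,\boldsymbol t(x))$, $(y,\boldsymbol t(y))$. It vanishes if $z$ is a coordinate function. Otherwise the chain rule gives
$$
E_{z_\nu}=R_\nu+\sum_{i=1}^3\partial_i\psi_\nu(u_\nu(y))\,E_{u_{\nu,i}}.
$$
By (3.8), $E_F=D_h$. Induction along the circuit therefore yields
$$
D_h=\sum_\nu\lambda_\nu(y)R_\nu,\tag{4.1}
$$
where the functions $\lambda_\nu$ are bounded in terms of $n$. Only smooth gates occur in (4.1). For the Lipschitzian gates, the terms involving $\lambda_\nu$ below are understood to be zero.

Now choose constants $A_\nu$ and $B_\nu$, starting from the last gate and going backward. Let $B_\nu$ be the total coefficient of $(\Delta z_\nu)^2$ in $\sum_{\nu'>\nu}A_{\nu'}|\Delta u_{\nu'}|^2$, and let $A_\nu=C^2B_\nu+C\sup|\lambda_\nu|$. Then
$$
N_\nu=A_\nu|\Delta u_\nu|^2-B_\nu(\Delta z_\nu)^2+\lambda_\nu(y)R_\nu\ \geq\ 0 .
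$$
This kernel is elementary, with
$$
w=(u_\nu,z_\nu),\qquad q=A_\nu|u_\nu|^2-B_\nu z_\nu^2,\qquad s=\big(2A_\nu u_\nu+\lambda_\nu\nabla\psi_\nu(u_\nu),\,-2B_\nu z_\nu-\lambda_\nu\big).
$$
In $\sum_\nu N_\nu$, the squares of the increments of all gate outputs cancel. By (4.1),
$$
\sum_\nu N_\nu=\sum_{j=1}^n\kappa_j(\Delta x_j)^2+D_h,
$$
where the numbers $\kappa_j$ are bounded by some $\kappa=\kappa(n)$. It remains to add the elementary kernels $(\kappa-\kappa_j)(\Delta x_j)^2$.

2: Repeat the backward construction with all $\lambda_\nu=0$ and with $B_\nu=1$ for the last gate. ∎

**Theorem 4.2.** *Let $f$ be of class $C^r$ on a neighborhood of $X$, where $r=4(n+2)^3$, and suppose that $\nabla^2f(x)$ is positive definite for every $x\in X$. Then $f$ is $4$-splittable on $X$.*

*Proof.* After an affine change of variables and multiplication by a cutoff, we may assume that $X\subset\Omega$ and $f\in C^r(\Omega)$. Given $\varepsilon>0$, choose a polynomial $P$ such that $h=f-P$ satisfies $\|h\|_r\leq\varepsilon$. Then
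$$
D_f=\big(\kappa\varepsilon|\Delta x|^2+D_h\big)+\langle\Delta x,H(x,y)\Delta x\rangle,
$$
where
$$
H(x,y)=\int_0^1(1-s)\nabla^2P(y+s\Delta x)\,ds-\kappa\varepsilon\,\mathrm{Id}.
$$
The first term is in $\mathscr C$ by Proposition 4.1(1), applied to $h/\varepsilon$. For small $\varepsilon$, $H$ is positive definite on $X\times X$, so the second term is in $\mathscr C$ by Lemma 2.4. Thus $D_f\in\mathscr C$.

Apply Lemma 2.3 to $D_f$. For $y\in X$, define the affine function
$$
\ell_y(x,u)=\Phi(p(y))+\langle p^*(y),(x,u)-p(y)\rangle-f(y)-\langle\nabla f(y),x-y\rangle .
$$
Identity (2.1) says that $\ell_y(p(x))=\Phi(p(x))-f(x)$ for all $x,y\in X$. The right-hand side does not depend on $y$, and $p(X)$ affinely spans $\mathbb R^n\times U$. Hence all the functions $\ell_y$ are equal to a single affine function $\ell$.

For $x\in X$ and $u\in U$, the subgradient inequality at $p(x)$ reads
$$
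\Phi(x,u)\geq\ell_x(x,u)+f(x),
$$
with equality when $(x,u)=p(x)$. Therefore $f(x)=\min_u(\Phi-\ell)(x,u)$, and $\Phi-\ell$ is a split function. ∎

### 4.2. The role of the hypotheses

The first part of the next result uses the entropy method of Vitushkin and Kolmogorov (see [20]). The second is a consequence of Saunderson's theorem.

**Proposition 4.3.** *Let $d\geq1$. Then the following hold.*

1. *Let $s$ be an integer with $2\leq s<2n/d$. The $d$-splittable functions form a meager subset of $C^s(\Omega)$. In particular, some $C^s$ function with positive definite Hessian is not $d$-splittable on $\Omega$.*
2. *Let $n=(d+3)(d+4)/2$. Some $C^\infty$ convex function on $\mathbb R^n$ is not $d$-splittable on $[-1,1]^n$.*

*Proof.* 1: Suppose that $f\in C^s(\Omega)$ satisfies (1.1). For $m\in\mathbb N$, the set of points at which the minimum is attained with $|u|\leq m$ is closed. By Baire's theorem, one of these sets contains a dyadic cube $B$.

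Fix $B$, $m$, $\dim U$, and the number of blocks. Fix also integer bounds for the norms of the $L_i$, and for the values and Lipschitz constants of the $g_i$ on a cube containing all their arguments. These choices define countably many classes, which cover the $d$-splittable functions.

Within a class, $f|_B$ depends in a Lipschitzian way on the $g_i$ and the $L_i$, for the uniform norm. By Lemma 2.1(2), the restrictions to $B$ have $\varepsilon$-entropy $O(\varepsilon^{-d/2})$. Since $d/2<n/s$, Lemma 2.1(3) shows that no class is dense in a ball of $C^s(\Omega)$. Finally, the functions with positive definite Hessian form a nonempty open set.

2: Identify $\mathbb R^n$ with the symmetric matrices of order $d+3$, using the entries as coordinates. Let $\psi\colon\mathbb R\to\mathbb R$ be convex and $C^\infty$, zero on $\left]-\infty,0\right]$, and positive elsewhere. Set
$$
f(x)=\int_{|e|=1}\psi(-\langle e,xe\rangle)\,de .
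$$
Then $f$ is convex and $C^\infty$, and $\{f\leq0\}$ is the positive semidefinite cone.

Suppose that (1.1) holds on $[-1,1]^n$. The compact set of positive semidefinite matrices of trace one is then a projection of an affine section of a product of intervals and of epigraphs in $\mathbb R^{d+1}$. Homogenize this description. The points at height zero project onto recession directions of that compact set, hence onto $0$. We obtain a lift of the positive semidefinite cone over cones of dimension at most $d+2$, which contradicts Lemma 2.1(4). ∎

**Remark 4.4.** By Proposition 4.3(1), the order of smoothness in Theorem 4.2 must grow at least linearly with $n$. We do not claim that the cubic order (1.2) is optimal, and we do not know whether the block size four can be lowered. Like Kolmogorov's theorem, Theorem 4.2 is an existence result. The number of blocks is large, and the blocks are defined by infinite constructions.

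## 5. Splitting of monotone operators

**Theorem 5.1.** *Let $A$ be a $C^r$ map from a neighborhood of $X$ to $\mathbb R^n$. Suppose that $\langle v,A'(x)v\rangle>0$ for every $x\in X$ and every $v\neq0$. Then Problem 1.4 has a solution with $d=4$.*

*Proof.* After a translation, a dilation, and a cutoff, we may assume that $X\subset\Omega$ and that $A$ is of class $C^r$ on $\Omega$. If $\|h\|_r\leq1$, Proposition 4.1(2) gives
$$
\kappa|\Delta x|^2+\Delta x_j\,\Delta h=\tfrac12(\Delta x_j+\Delta h)^2+\tfrac12\big(\kappa|\Delta x|^2-(\Delta h)^2\big)+\tfrac12\big(\kappa|\Delta x|^2-(\Delta x_j)^2\big)\in\mathscr C.
$$
Choose a polynomial map $P$ such that each component of $A-P$ has $C^r$ norm at most $\varepsilon$. Summing over the components, we get
$$
n\kappa\varepsilon|\Delta x|^2+\langle\Delta x,\Delta(A-P)\rangle\in\mathscr C.
$$
For small $\varepsilon$, Lemma 2.4 applies to the symmetric part of $\int_0^1P'(y+s\Delta x)\,ds-n\kappa\varepsilon\,\mathrm{Id}$. Adding the two kernels gives $\langle\Delta x,\Delta A\rangle\in\mathscr C$.

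Apply Lemma 2.3 to $\frac12\langle\Delta x,\Delta A\rangle$. Adding (2.1) to the same identity with $x$ and $y$ exchanged yields $\langle\Delta x,\Delta A\rangle=\langle\Delta p,\Delta p^*\rangle$. Hence $e(x)=(Ax,0)-p^*(x)$ satisfies $\langle\Delta p,\Delta e\rangle=0$.

Fix $x_0\in X$, and put $\bar p=p-p(x_0)$ and $\bar e=e-e(x_0)$. Then
$$
(\forall x,y\in X)\qquad\langle\bar p(x),\bar e(y)\rangle+\langle\bar p(y),\bar e(x)\rangle=0.\tag{5.1}
$$
Since $\bar p(X)$ spans $\mathbb R^n\times U$, (5.1) shows that every linear relation among the vectors $\bar p(x)$ also holds among the vectors $\bar e(x)$. Thus $\bar e=S\bar p$ for some linear operator $S$, which is skew by (5.1).

Add to $\Phi$ the linear form with gradient $e(x_0)-Sp(x_0)$. The result is a split function $\Psi=\sum_ig_i\circ L_i$ such that
$$
(\forall x\in X)\qquad(Ax,0)\in Sp(x)+\partial\Psi(p(x)).
$$
This is the forward implication in (1.4).

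Conversely, suppose that $x\in\operatorname{int}X$ and $(x^*,0)\in(S+\partial\Psi)(x,u)$. The monotonicity of $S+\partial\Psi$ gives $\langle y-x,Ay-x^*\rangle\geq0$ for all $y\in X$. Take $y=x+sv$, divide by $s$, and let $s\downarrow0$. Then $\langle v,Ax-x^*\rangle\geq0$ for every $v$, so $x^*=Ax$. ∎

## 6. Applications

**Example 6.1 (nonlinear composite minimization).** Let $f_1,\dots,f_m$ satisfy the hypotheses of Theorem 4.2 on $\Omega$. Let $\phi_1,\dots,\phi_m\colon\mathbb R\to\left]-\infty,+\infty\right]$ be proper, lower semicontinuous, convex, increasing, and nonconstant. Suppose that some $\bar x\in\Omega$ satisfies $f_j(\bar x)\in\operatorname{int}\operatorname{dom}\phi_j$ for all $j$, and consider the problem
$$
\underset{x\in\Omega}{\text{minimize}}\ \ \sum_{j=1}^m\phi_j\big(f_j(x)\big).\tag{6.1}
$$
Constraints $f_j(x)\leq0$ correspond to the indicator function $\phi_j=\iota_{]-\infty,0]}$.

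By Theorem 4.2, $f_j(x)=\min_{u_j}G_j(M_j(x,u_j))$, where $M_j$ is linear and $G_j$ is a separable sum of real-valued convex functions of four variables. Let $V$ be the vector space of those $(x,y_1,\dots,y_m)$ for which each $y_j$ equals $M_j(x,u_j)$ for some $u_j$. Since the $\phi_j$ are increasing, the solutions to (6.1) are exactly the $x$-components of the minimizers of
$$
\iota_\Omega(x)+\iota_V(x,y_1,\dots,y_m)+\sum_{j=1}^m\phi_j\big(G_j(y_j)\big).\tag{6.2}
$$
The first two terms are polyhedral, and the others are finite near a feasible point above $\bar x$. The subdifferential sum rule therefore holds [17, Theorem 23.8], and the optimality condition for (6.2) is a solvable instance of [6, Problem 1.6].

The algorithm of [6, Theorem 5.5] thus produces a sequence whose $x$-components converge to a solution of (6.1). Apart from scalar computations and the projections onto $\Omega$ and $V$, it uses only values and proximity operators of convex functions of four variables, whatever the value of $n$.

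**Example 6.2 (lifts of smooth convex bodies).** Let $K\subset\mathbb R^n$ be a convex body whose boundary is of class $C^r$ and has positive principal curvatures. Then $K$ is a projection of an affine section of a finite product of closed convex sets of dimension at most five.

To see this, assume that $0\in\operatorname{int}K$, let $\gamma$ be the gauge of $K$, and let $X$ be a box containing $K$. Away from the origin, $a=\gamma^2-1$ is of class $C^r$ and has a positive definite Hessian. Let $b=\varepsilon|\cdot|^2-\frac12$, with $\varepsilon>0$ so small that $b\leq-\frac14$ on $X$. Let $\psi$ be a convex $C^\infty$ function that equals $\max\{0,\cdot\}$ outside $\left]-\frac18,\frac18\right[$, and set $f=b+\psi(a-b)$.

Near the origin, $f=b$. Elsewhere, $\nabla^2f$ dominates a convex combination of $\nabla^2a$ and $\nabla^2b$. Hence Theorem 4.2 applies to $f$. On $X$, we have $f=a$ where $a\geq-\frac18$, and $f<0$ elsewhere. Thus $K=\{x\in X\mid f(x)\leq0\}$, and the epigraphs of the blocks in (1.1) give the asserted description.

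The block size of a lift, which is unbounded over all convex bodies [18], is therefore bounded over all sufficiently smooth, positively curved ones. For semialgebraic bodies, Scheiderer [19] obtained such a bound with second-order cones as blocks.
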